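\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.02in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}

\title{Symmetry Breaking in Quantum XXZ Models\\ without Reflection Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quantum XXZ models with anisotropies in $[-1,1]$ and non-uniform couplings. We show that, for every sufficiently large spin, rotational symmetry is spontaneously broken at low temperature in dimensions $d\geq 3$ and in the ground state in dimension two. The proof does not use reflection positivity. It covers the easy-plane ferromagnet and the Heisenberg antiferromagnet with random couplings.
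\end{abstract}

\section{Introduction}

A quantum spin system is \textbf{spontaneously magnetised} if the magnetisation induced by an external field survives when the field is removed after the infinite-volume limit. For a continuous symmetry, the classical route to this property is the infrared bound of Dyson, Lieb and Simon \cite{DLS}. Together with its refinements \cite{NP,KLS1,KLS2,KK,U}, it gives order for the XY model, the Heisenberg antiferromagnet and the models between them, at low temperature for $d\geq3$ and, outside some spin-$\frac12$ cases, in the ground state for $d=2$. See \cite{BU} for a survey.

The infrared bound rests on \emph{reflection positivity}, which imposes two restrictions. First, the lattice and the couplings must have exact mirror symmetries, so that arbitrarily weak disorder is excluded. (For the spin-$\frac12$ XY model, correlation inequalities relax this; see \cite{BLU}.) Second, the anisotropy $\Delta$ in \eqref{eq:H} below must satisfy $\Delta\leq0$. Reflection positivity fails for the isotropic ferromagnet $\Delta=1$ \cite{Speer}, and this model was only recently shown to be spontaneously magnetised on $\Z^d$, for all $d\geq3$ and all spins \cite{OAI1}; see also \cite{OAI2}. To our knowledge, the \emph{easy-plane ferromagnet} $0<\Delta<1$ has remained open for every value of the spin, as has N\'eel order for the antiferromagnet with generic couplings. Methods that avoid reflection positivity are available for classical spins \cite{FS,Bal,GS}. They do not settle the quantum problem even at large spin, since the error in the classical approximation of the free energy \cite{Lieb} does not vanish with the field.

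In this paper we remove both restrictions for all sufficiently large spins. Fix an integer $R\geq1$ and a graph $G=(V,E)$ with degrees at most $R$. Give each edge $e$ a coupling $J_e\in[1,R]$ and an anisotropy $\Delta_e\in[-1,1]$. For finite $\Lambda\subseteq V$, the \textbf{XXZ Hamiltonian} with spin $S\in\{\frac12,1,\frac32,\ldots\}$ is
\begin{equation}\label{eq:H}
H_{\Lambda,h}=-\sum_{e=\{x,y\}\subseteq\Lambda}J_e\bigl(S^1_xS^1_y+S^2_xS^2_y+\Delta_eS^3_xS^3_y\bigr)-h\sum_{x\in\Lambda}S^1_x .
\end{equation}
At $h=0$ it is invariant under rotations about the third axis. The magnetisation is
\[
m_\Lambda(\beta,h)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\frac{\Tr S^1_xe^{-\beta H_{\Lambda,h}}}{\Tr e^{-\beta H_{\Lambda,h}}},
\]
and $\partial\Lambda$ denotes the set of vertices of $\Lambda$ with a neighbour outside $\Lambda$.

Adapting the terminology of \cite{BST}, we call a map from $\Z^d$ to a graph \textbf{$R$-regular} if it is at most $R$-to-one and sends neighbours to vertices at distance at most $R$. We say that $G$ \textbf{carries} $\Z^d$ if each vertex is the image of the origin under such a map. For suitable $R$ this holds for every connected periodic lattice of dimension at least $d$.

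\begin{theorem}\label{thm:main}
For every $R\geq1$ and $\varepsilon>0$ there exists $S_0<\infty$ such that the following hold whenever $S\geq S_0$, $\beta\geq S_0/S^2$, $h>0$, and $\Lambda\subseteq V$ is finite and non-empty.
\begin{enumerate}
\item[\emph{(1)}] If $G$ carries $\Z^3$ then
\[m_\Lambda(\beta,h)\geq(1-\varepsilon)S-\frac{8S^3|\partial\Lambda|}{h|\Lambda|}.\]
\item[\emph{(2)}] If $G$ carries $\Z^2$ then
\[m_\Lambda(\beta,h)\geq(1-\varepsilon)S-\frac{8S^3|\partial\Lambda|}{h|\Lambda|}-\frac{4S}{\beta h}.\]
\end{enumerate}
\end{theorem}

Letting $\Lambda$ grow along boxes $\Lambda_L$ gives the following.

\begin{corollary}\label{cor:Zd}
Let $G=\Z^d$ with $R\geq 2d$, and let $S\geq S_0(R,\varepsilon)$. For every choice of $J_e\in[1,R]$ and $\Delta_e\in[-1,1]$,
\begin{align*}
\liminf_{h\downarrow0}\liminf_{L\to\infty}m_{\Lambda_L}(\beta,h)&\geq(1-\varepsilon)S &&\text{if $d\geq3$ and $\beta\geq S_0/S^2$,}\\
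\liminf_{h\downarrow0}\liminf_{L\to\infty}\lim_{\beta\to\infty}m_{\Lambda_L}(\beta,h)&\geq(1-\varepsilon)S &&\text{if $d\geq2$.}
\end{align*}
\end{corollary}

Our $S_0$ is very large, and the problem for small spins, including $S=\frac12$, remains open. Note also that our conclusions concern spontaneous magnetisation. We do not estimate the two-point function of the finite-volume state at $h=0$.

Theorem~\ref{thm:main} follows from a statement about random loops. A \textbf{network} has a finite set of \textbf{nodes}, each of which is either \textbf{pinned} or \textbf{free}. Every node has an upper and a lower \textbf{side}, with $n$ \textbf{ports} on each. A \textbf{wiring} is a perfect matching of all the ports, whose pairs we call \textbf{wires}. A \textbf{switching} is a choice, at each free node, of a bijection between its lower and upper ports. Together these partition the wires into \textbf{closed loops}, which visit only free nodes, and \textbf{arcs}, which run between two ports of pinned nodes. In a \textbf{random network}, the wiring has an arbitrary law, and given the wiring each switching has probability proportional to $2^{\#\{\text{closed loops}\}}$.

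A \textbf{skeleton} is a deterministic simple graph $\Gamma$, some of whose vertices are nodes, in which every neighbour of a free node is a node. An edge of $\Gamma$ is \textbf{active} if one of its endpoints is a free node. An active edge is \textbf{$M$-thick} if some side of one endpoint is joined to some side of the other by at least $M$ wires, and is \textbf{$M$-thin} otherwise.

\begin{theorem}[Thick edges suffice]\label{thm:network}
For every $R\geq1$ and $\varepsilon>0$ there exist $M<\infty$ and $\delta>0$, not depending on $n$, with the following property. Let $\Gamma$ be a skeleton with degrees at most $R$ for a random network, and suppose that
\begin{equation}\label{eq:thin}
\pr(\text{every edge of $F$ is $M$-thin})\leq\delta^{|F|}
\end{equation}
for every set $F$ of active edges. If a free node $o$ is the image of the origin under an $R$-regular map $\Z^3\to\Gamma$, then each port of $o$ lies on a closed loop with probability at most $\varepsilon$.
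\end{theorem}

\noindent\textbf{Corollaries for the antiferromagnet.}
Suppose that $G$ is bipartite, and write $(-1)^x$ for the sign of the class of $x$. Rotating the spins of the odd class by $\pi$ about the third axis turns
\[
\sum_{e=\{x,y\}\subseteq\Lambda}J_e\,\mathbf S_x\cdot\mathbf S_y-h\sum_{x\in\Lambda}(-1)^xS^1_x
\]
into \eqref{eq:H} with $\Delta_e=-1$. This proves the following.

\begin{corollary}
The bounds of Theorem~\ref{thm:main} hold for the staggered magnetisation of the Heisenberg antiferromagnet on a bipartite graph. In particular, for large spin and arbitrary couplings in $[1,R]$, there is spontaneous staggered magnetisation on every connected bipartite periodic lattice, at low temperature if $d\geq3$ and in the ground state if $d\geq2$.
\end{corollary}

\noindent\textbf{About the proof and organisation.}
Part of our proof resembles an argument of Halberstam and Hutchcroft \cite{HH}, who, building on \cite{HP}, studied collisions of two conditionally independent walks in a dynamic random environment. Their walk is an average of random bijections, so it preserves counting measure in every environment. Mass transport then bounds a quantity that is \emph{quadratic} in the transition probabilities, namely the total weight of last collisions, and a soft geometric estimate replaces any analysis of the heat kernel.

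We too consider a walk in a space-time environment, namely the one that is left when the closed loops are deleted, about which we know very little in advance. In Section~\ref{sec:walk} we show that paths in this environment have the exit law of a random walk that averages bijections. We then prove a counterpart of the last-collision bound, Lemma~\ref{lem:collision}. Where \cite{HH} combine their bound with confinement to force collisions, we combine ours with good connectivity to prevent loops from closing. Section~\ref{sec:witness} shows that any failure of connectivity is witnessed by a set of edges of low entropy that is itself well connected. In Section~\ref{sec:proof} these two facts give a Peierls argument for Theorem~\ref{thm:network}, from which we deduce Theorem~\ref{thm:main}.

Several ingredients are borrowed. The loop representation is due to T\'oth \cite{Toth}, Aizenman and Nachtergaele \cite{AN} and Ueltschi \cite{U}, with higher spins treated by symmetrisation as in \cite{N}. Lemma~\ref{lem:exit} is a form of the BEST theorem \cite{BEST}, and we prove it by averaging determinants over random permutations, in the spirit of \cite{MSS}. The use of binary trees of boxes follows \cite{Sz,Rath}. For a different approach to long loops, for the unweighted interchange process in $d\geq5$, see \cite{ES}.

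\section{Random networks}\label{sec:networks}

Given the wiring and the switching of a random network, orient every closed loop and every arc by an independent fair coin. Independently, colour every arc red or blue by a fair coin. Wires inherit these orientations and colours. Wires on closed loops have no colour.

The number of arcs is $n$ times the number of pinned nodes, and the factor $2$ carried by each closed loop is cancelled by the probability of its orientation. Hence, given the wiring, the switching and the orientation are \emph{uniformly distributed on compatible pairs}.

\medskip
\noindent\textbf{Junctions.}
Once the wires are oriented, each free node $v$ splits into two \textbf{junctions}, $v^\uparrow$ and $v^\downarrow$. The inputs of $v^\uparrow$ are the wires pointing into lower ports of $v$, and its outputs are the wires pointing out of upper ports. For $v^\downarrow$ we exchange the two sides. A compatible switching is precisely a bijection from inputs to outputs at each junction. Thus, given the wiring and the orientation, these bijections are independent and uniform.

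Let $g$ be a real function on the junctions, extended by zero to the pinned nodes. For a wire $e$, let $\nabla g(e)$ be the value of $g$ at the head of $e$ minus its value at the tail. We set
\[
\hat g(v)=\max\{|g(v^\uparrow)|,|g(v^\downarrow)|\}
\]
at free nodes, and $\hat g=0$ everywhere else.

\subsection{Returns via a collision identity}\label{sec:walk}

Fix the wiring and a set $T$ of wires. Mark one end of each $t\in T$, and let $v(t)$ be the node at that end. The \textbf{trace} of $t$ is the path obtained by leaving $t$ through its marked end and continuing until we reach a wire of $T$ or a pinned node. In the first case we say that $t$ \textbf{returns}. This does not depend on the orientations or colours, and every wire of $T$ that lies on a closed loop returns.

Given $T'\subseteq T$, call a wire \textbf{spare} if it lies on an arc, is not in $T$, and is not on the trace of any wire of $T'$. The next proposition says that many returns are unlikely if the spare wires connect $T$ well to the pinned nodes.

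\begin{proposition}\label{prop:returns}
Let $\emptyset\neq T'\subseteq T$ and $\alpha>0$, and suppose that $\rho:=2\alpha|T|/|T'|\leq1$. Let $\mathcal A$ be the event that
\begin{enumerate}
\item[\emph{(i)}] every wire of $T'$ returns;
\item[\emph{(ii)}] the wires of $T'$ all point towards their marked ends, or all point away from them; and
\item[\emph{(iii)}] $\sum_{t\in T}\hat g(v(t))^2\leq\alpha\sum_{e\text{ spare}}\nabla g(e)^2$ for every function $g$ on the junctions.
\end{enumerate}
Then the conditional probability of $\mathcal A$ given the wiring is at most $2\rho^{|T'|/4}$.
\end{proposition}

The proof uses two lemmas, which we state in an abstract setting. Let $\Omega$ be a finite set. Let $(I_b)$ and $(O_b)$ be two families, each consisting of disjoint non-empty subsets of $\Omega$, with $|I_b|=|O_b|$ for every $b$. Elements in no $I_b$ are \textbf{terminal}, and elements in no $O_b$ are \textbf{initial}. Choose independent uniform bijections $I_b\to O_b$. These partition $\Omega$ into cycles and paths, and we assume that with positive probability there are no cycles. For a set $B$ of terminal elements, put
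\[
\psi(e)=\pr(\text{the path from $e$ ends in $B$}\mid\text{no cycles}),\qquad
\psi_b=\frac1{|O_b|}\sum_{e\in O_b}\psi(e).
\]
The first lemma identifies $\psi$ with a hitting probability for the random walk that steps from any element of $I_b$ to a fresh uniform element of $O_b$.

\begin{lemma}\label{lem:exit}
We have $\psi(e)=\psi_b$ for every $b$ and every $e\in I_b$.
\end{lemma}

\begin{proof}
Let $U(e,e')$ be the indicator that $e$ is mapped to $e'$, and let $P=\E U$. We claim that every minor of $U$ has expectation equal to the corresponding minor of $P$. Both matrices are supported on the blocks $I_b\times O_b$. A minor therefore either vanishes identically or is, up to a fixed sign, a product of minors of distinct blocks. By independence it suffices to treat one block. The claim is clear for minors of size at most one. A larger minor of $U$ has mean zero, since exchanging two rows of the block preserves its law, and the corresponding minor of $P$ vanishes, since the block has rank one.

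The minors of $I-U$ are fixed linear combinations of minors of $U$, so
\[
\E\det(I-U)=\det(I-P)\qquad\text{and}\qquad\E\adj(I-U)=\adj(I-P).
\]
Let $t$ be terminal. If there are no cycles then $U$ is nilpotent, so $\det(I-U)=1$ and $\adj(I-U)(e,t)=\sum_{j\geq0}U^j(e,t)$ is the indicator that the path from $e$ ends at $t$. If there is a cycle, the rows of $I-U$ indexed by it sum to zero. Row $t$ is not among them, so both $\det(I-U)$ and $\adj(I-U)(e,t)$ vanish. It follows that $\det(I-P)=\pr(\text{no cycles})>0$ and that $\psi=(I-P)^{-1}\mathbf 1_B$. In particular $\psi=P\psi$ off $B$.
\end{proof}

Start one backward walk from each element of $B$. By the formula just proved, $\psi(e)$ is their expected total number of visits to $e$. Thus $\psi(e)^2$ is the expected number of collisions at $e$ between two independent such families, where each pair of visits counts as a collision. Transporting this mass gives a bound that holds in every environment.

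\begin{lemma}[Collision identity]\label{lem:collision}
We have
\[
\sum_b\sum_{e\in O_b}(\psi(e)-\psi_b)^2+\sum_{e\text{ initial}}\psi(e)^2=|B|.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exit}, the inner sum equals $\sum_{e\in O_b}\psi(e)^2-\sum_{e\in I_b}\psi(e)^2$. Summing over $b$ gives $\sum_{e\text{ terminal}}\psi(e)^2-\sum_{e\text{ initial}}\psi(e)^2$, and $\psi=\mathbf 1_B$ on the terminal elements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:returns}]
Reversing all orientations preserves the law, exchanges $v^\uparrow$ with $v^\downarrow$, and does not affect (i) or (iii). At the cost of a factor $2$, we may therefore condition on an orientation in which every $t\in T'$ points towards its marked end. We may also assume that $v(t)$ is free for all $t\in T'$, since otherwise (i) fails.

Cut each $t\in T$ into a first half $t^-$, which is terminal, and a second half $t^+$, which is initial. Wires pointing into pinned nodes are also terminal, and those pointing out of pinned nodes are initial. Reveal all the cycles of the resulting system, that is, all closed loops disjoint from $T$, and delete their wires.

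We will go on to reveal and delete paths that start at initial elements. At each stage, the information revealed consists of some values of the bijections, together with the fact that no further cycle exists. The remaining bijections are therefore distributed as independent uniform bijections conditioned to have no cycles. So the two lemmas apply to the undeleted elements, with $B$ the set of undeleted halves $t^-$.

Repeat the following step $\lceil|T'|/2\rceil$ times. Compute the current function $\psi$, choose an unused $t\in T'$ minimising $\psi(t^+)$, with ties broken by a fixed rule, and reveal and delete the path from $t^+$. The halves $t^+$ of unused wires are still present, because they are initial. Call the step \emph{exceptional} if $\psi(t^+)\leq\sqrt\rho$ and the path ends in $B$. Given the past, a step is exceptional with probability at most $\sqrt\rho$. It therefore suffices to prove that every step is exceptional on $\mathcal A$.

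Consider any step. Let $g(b)=\psi_b$ at each junction $b$ that still has an input, and $g(b)=0$ otherwise. A spare wire $e$ is never deleted, and by Lemma~\ref{lem:exit} the value of $g$ at its head is $\psi(e)$. Hence $\nabla g(e)^2$ is the term indexed by $e$ in Lemma~\ref{lem:collision}. It appears in the first sum if the tail of $e$ is free and in the second if the tail is pinned. Since $\psi(t^+)\leq\hat g(v(t))$, property (iii) gives
\[
\sum_{t\in T'\text{ unused}}\psi(t^+)^2\leq\alpha\sum_{e\text{ spare}}\nabla g(e)^2\leq\alpha|T|.
\]
At least $|T'|/2$ wires are unused, so the chosen one has $\psi(t^+)^2\leq\rho$. Its path ends in $B$ by (i).
\end{proof}

\subsection{Witnesses for poor connectivity}\label{sec:witness}

This section is deterministic, and is the only part of the argument that uses the dimension. Given a graph with a distinguished set of \textbf{bad} edges, write
\[
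\cE(f)=\sum_{\{v,v'\}\text{ not bad}}(f(v)-f(v'))^2,
\]
where the sum is over edges. We write $e^-$ for the tail of an oriented edge $e$ of this graph.

\begin{proposition}\label{prop:witness}
Let $\Gamma$ have degrees at most $R$, and let $o$ be the image of the origin under an $R$-regular map $\phi:\Z^3\to\Gamma$. There exist $C_0=C_0(R)$ and families $\cW_q$, $q\geq1$, with $|\cW_q|\leq C_0^q$, whose members are sets of $q$ distinct edges, each given an orientation, such that the following holds. For every finite set of bad edges, either
\begin{equation}\label{eq:alt1}
f(o)^2\leq C_0\,\cE(f)\qquad\text{for all finitely supported $f$,}
\end{equation}
or there is a set $W\in\bigcup_q\cW_q$ of bad edges such that
\begin{equation}\label{eq:alt2}
\sum_{e\in W}f(e^-)^2\leq C_0\,\cE(f)\qquad\text{for all finitely supported $f$.}
\end{equation}
\end{proposition}

We call such a set $W$ a \textbf{witness}. We first prove a version for sites of $\Z^3$. For $D\subseteq\Z^3$, let $\cE_D(f)$ be the sum of $(f(z)-f(z'))^2$ over the edges with both endpoints outside $D$. A site is \textbf{$D$-exposed} if it lies outside $D$ and has a neighbour in $D$.

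\begin{lemma}\label{lem:Z3}
There exist $C<\infty$ and a family of non-empty finite subsets of $\Z^3$, with at most $C^s$ members of size $s$, such that the following holds. For every finite $D\subseteq\Z^3$ there is a set $W$, which is either $\{0\}$ or a member of the family consisting of $D$-exposed sites, with
\[
\sum_{w\in W}f(w)^2\leq C\,\cE_D(f)\qquad\text{for all finitely supported $f$.}
\]
\end{lemma}

\begin{proof}
Let $\kappa=50^3$ and $L=10^4$. Put $Q(z)=Lz+\{0,\ldots,L-1\}^3$, and let $Q^+(z)$ be the union of $Q(z)$ and the six boxes adjacent to it. Starting from $D_0=D$ and $f_0=f$, define
\[
D_{j+1}=\{z:|D_j\cap Q(z)|\geq\kappa\},\qquad f_{j+1}(z)=\text{a median of $f_j$ on $Q(z)$}.
\]
The sizes of $D_j$ and of the support of $f_j$ decrease geometrically, so both sets are empty for large $j$. Write $E_j=\cE_{D_j}(f_j)$, and let $E_j(Q)$ be the part of this sum coming from edges inside $Q$.

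\medskip
\noindent\emph{Step 1: the energy contracts.}
Let $z,z'\notin D_{j+1}$ be adjacent. Choose independent uniform points $u\in Q(z)$ and $u'\in Q(z')$, and join them by adjusting the three coordinates in turn. This path stays in $Q(z)\cup Q(z')$, has length at most $4L$, and visits any given site with probability at most $3L^{-2}$. It therefore meets $D_j$ with probability at most $6\kappa L^{-2}\leq1/8$. By the definition of a median, $|f_j(u)-f_j(u')|\geq|f_{j+1}(z)-f_{j+1}(z')|$ with probability at least $1/4$. Applying Cauchy--Schwarz along the path and taking expectations gives
\[
\tfrac18\bigl(f_{j+1}(z)-f_{j+1}(z')\bigr)^2\leq4L\cdot3L^{-2}\,E_j\bigl(Q(z)\cup Q(z')\bigr).
\]
Each edge lies in at most six such unions. Hence $E_{j+1}\leq576E_j/L$, and so
\begin{equation}\label{eq:contract}
E_j\leq4^{-j}E_0.
\end{equation}

The same paths, with $u$ and $u'$ both in $Q(z)$, show that if $z\notin D_{j+1}$ then $Q(z)\setminus D_j$ has a component containing at least $7/8$ of $Q(z)$. We call it the giant. It contains a site where $f_j\geq f_{j+1}(z)$ and a site where $f_j\leq f_{j+1}(z)$. Say that $y$ is \emph{attached} to $z$ at level $j$ if $y$ is connected to this giant within $Q^+(z)\setminus D_j$. In that case Cauchy--Schwarz along a simple path gives
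\begin{equation}\label{eq:attached}
\bigl(f_j(y)-f_{j+1}(z)\bigr)^2\leq7L^3E_j\bigl(Q^+(z)\bigr).
\end{equation}

\noindent\emph{Step 2: exposed sites branch.}
We claim that if $z$ is $D_{j+1}$-exposed, then at least $50$ sites that are $D_j$-exposed are attached to it. Let $z'\in D_{j+1}$ be a neighbour of $z$, let $Q=Q(z)\cup Q(z')$, and let $\mathcal C$ be the component of $Q\setminus D_j$ containing the giant of $Q(z)$. Let $Y$ be the set of sites of $\mathcal C$ with a neighbour in $Q\setminus\mathcal C$. Every site of $Y$ is $D_j$-exposed and attached to $z$.

Suppose that $|Y|<50$. An axis-parallel line of $Q$ that avoids $Y$ lies entirely inside or entirely outside $\mathcal C$. At most $|Y|^3<\kappa$ sites have all three of their lines meeting $Y$, while $|Q\setminus\mathcal C|\geq\kappa$. So some line lies entirely outside $\mathcal C$. Of the lines through its sites in a second direction, all but at most $50$ also lie outside $\mathcal C$. The same holds for the lines through the resulting sites in the third direction. Thus $|\mathcal C|\leq(100/L)|Q|$, contradicting $|\mathcal C|\geq\frac7{16}|Q|$.

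\medskip
\noindent\emph{Step 3: construction of $W$.}
If $D_j\cap Q(0)=\emptyset$ for all $j$, set $W_j=\{0\}$ for all $j$. Otherwise let $N$ be the largest index with $D_N\cap Q(0)\neq\emptyset$, and set $W_j=\{0\}$ for $j>N$. Since $0\notin D_{N+1}$, the set $Q(0)\setminus D_N$ has a giant. This giant is not all of $Q(0)$, so it contains a $D_N$-exposed site, which we take as the only element of $W_N$.

For $j=N-1,\ldots,0$, we form $W_j$ by giving each $z\in W_{j+1}$ two children that are $D_j$-exposed and attached to $z$. By Step 2 the children can all be chosen distinct, since $Q^+(z)$ meets only $24$ other sets $Q^+(z')$. Let $W=W_0$. When $N$ exists, $W$ has $2^N$ elements, and there are at most $(7L^3)^{2^{N+1}}$ possibilities for it as $D$ varies. These possibilities form our family.

In both cases each $w\in W$ has ancestors $w_j\in W_j$, with $w_0=w$ and with $w_j$ attached to $w_{j+1}$ at level $j$, and
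\[
f(w)=\sum_{j\geq0}\bigl(f_j(w_j)-f_{j+1}(w_{j+1})\bigr).
\]
Each site of $W_{j+1}$ is an ancestor of at most $2^{j+1}$ elements of $W$, and each edge lies in at most seven of the sets $Q^+(z)$. Minkowski's inequality, \eqref{eq:attached} and \eqref{eq:contract} give
\[
\Bigl(\sum_{w\in W}f(w)^2\Bigr)^{1/2}\leq\sum_{j\geq0}\bigl(2^{j+1}\cdot49L^3\cdot4^{-j}E_0\bigr)^{1/2},
\]
which is a constant multiple of $E_0^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:witness}]
Here $C$ denotes constants depending only on $R$. Let $D$ be the finite set of $z\in\Z^3$ for which $\phi(z)$ is within distance $R$ of an endpoint of a bad edge. If $z,z'\notin D$ are adjacent, a geodesic from $\phi(z)$ to $\phi(z')$ has length at most $R$ and contains no bad edge. Each edge of $\Gamma$ is used by at most $C$ such pairs, so $\cE_D(f\circ\phi)\leq C\cE(f)$.

Apply Lemma~\ref{lem:Z3}. If it produces $\{0\}$ then \eqref{eq:alt1} holds. Otherwise it produces a set of $s$ exposed sites. For each such site $w$, choose a bad edge $e_w$, oriented so that its tail is as close as possible to $\phi(w)$ among all endpoints of bad edges. This distance is at most $2R$, and by minimality a geodesic from $\phi(w)$ to $e_w^-$ contains no bad edge. These geodesics have bounded overlap, so
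\[
\sum_wf(e_w^-)^2\leq2\sum_wf(\phi(w))^2+C\cE(f)\leq C\cE(f).
\]
Each edge is chosen by at most $C$ sites. Discarding repetitions leaves a set $W$ of $q\geq s/C$ distinct bad edges satisfying \eqref{eq:alt2}. The number of sets of size $q$ that can arise in this way is at most $\sum_{s\leq Cq}C^s\leq C_0^q$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first prove Theorem~\ref{thm:network}, by showing that each possible witness is very unlikely to occur. The colours serve to keep the paths that we explore apart from the wires that provide connectivity.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Let $M=kr$, where the integers $k\geq1$ and $r\geq4$ will be chosen at the end. For each thick edge of $\Gamma$, choose a \textbf{bundle} of $M$ wires joining one side of one endpoint to one side of the other, and divide it into $r$ \textbf{groups} of $k$ wires. These choices depend only on the wiring. A wire of the bundle that lies on an arc has one of four \textbf{types}, given by its colour and its direction along the edge. A group is \textbf{complete} if all four types occur in it.

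Declare an active edge to be bad if it is thin or if fewer than $r/2$ of its groups are complete. Inactive edges are never bad, so there are finitely many bad edges. Let $C_0$ and $\cW_q$ be as in Proposition~\ref{prop:witness}.

\medskip
\noindent\emph{Step 1: comparison of energies.}
Let $T'\subseteq T$ be sets of wires as in Section~\ref{sec:walk}. Suppose that one of the two colours does not occur in $T'$, and that the bundle of each active edge that is not bad contains at most one wire of $T$. We claim that
\begin{equation}\label{eq:compare}
\cE(\hat g)\leq\frac4r\sum_{e\text{ spare}}\nabla g(e)^2\qquad\text{for every $g$.}
\end{equation}
Inactive edges contribute nothing to the left side. Let $\{v,v'\}$ be active and not bad. Every wire of the missing colour outside $T$ is spare, so the bundle has at least $r/2-1\geq r/4$ spare wires in each direction. Those in one direction all join the same junction of $v$ to the same junction of $v'$, and those in the opposite direction join the other two junctions. (A pinned node may be regarded as two junctions at which $g=0$.) Thus $|\hat g(v)-\hat g(v')|$ is at most the larger of the two corresponding values of $|\nabla g|$. Distinct bundles are disjoint, and \eqref{eq:compare} follows.

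\medskip
\noindent\emph{Step 2: the well-connected case.}
Let $t$ be the wire at the given port of $o$, marked at that port, and take $T=T'=\{t\}$. Suppose that $t$ lies on a closed loop and that \eqref{eq:alt1} holds. By \eqref{eq:compare}, the event of Proposition~\ref{prop:returns} then occurs with $\alpha=4C_0/r$. For $r\geq8C_0$ this has probability at most $2(8C_0/r)^{1/4}$.

\medskip
\noindent\emph{Step 3: the cost of a witness.}
Fix $W\in\cW_q$ and let $p=\lceil q/2\rceil$. If $W$ is a witness, it has a subset $W'$ of $p$ active edges that are all thin or all thick. There are at most $2^q$ choices of $W'$, and for each of them the first possibility has probability at most $\delta^p$.

For the second, condition on a wiring in which the edges of $W'$ are thick. If $W$ is a witness, more than half of the groups in each of these bundles are incomplete. Averaging over the choice of one group from each bundle gives
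\begin{equation}\label{eq:average}
\pr(W\text{ is a witness})\leq2^p\max_T\,\pr(W\text{ is a witness and all the groups in $T$ are incomplete}),
\end{equation}
where $T$ ranges over unions of one group from each bundle of $W'$ and the probabilities are conditional on the wiring. Fix such a set $T$, so that $|T|=kp$. Mark each wire in the bundle of $e\in W'$ at its end at $e^-$. We split the event on the right of \eqref{eq:average} into two cases.

First suppose that at most half of the wires of $T$ return. This event is determined by the switching, on which we now condition. A wire of $T$ that does not return is the first or last wire of $T$ on some arc. We can therefore select at least $kp/4$ wires of $T$ lying on distinct arcs, and their types are independent and uniform. Summing over the choice of a missing type for each group, the probability that all groups are incomplete is at most
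\[
4^p(3/4)^{kp/4}.
\]

Now suppose that more than half of the wires of $T$ return. By pigeonholing twice, there is a set $T'\subseteq T$ of at least $kp/8$ returning wires that satisfies (ii) of Proposition~\ref{prop:returns} and in which one colour does not occur. If $W$ is a witness then $T$ lies in bundles of bad edges, so \eqref{eq:alt2} and \eqref{eq:compare} give
\[
\sum_{t\in T}\hat g(v(t))^2=k\sum_{e\in W'}\hat g(e^-)^2\leq\frac{4C_0k}r\sum_{e\text{ spare}}\nabla g(e)^2
\]
for every $g$. Apply Proposition~\ref{prop:returns} with $\alpha=4C_0k/r$, so that $\rho\leq64C_0k/r$, and sum over $T'$. If $r\geq64C_0k$, this case has probability at most
\[
2^{kp}\cdot2\,(64C_0k/r)^{kp/32}.
\]

\noindent\emph{Step 4: choice of constants.}
Let $\delta\in(0,1)$ be small enough that $3\sum_{q\geq1}(2C_0\sqrt\delta)^q\leq\varepsilon/2$. Choose $k$ so that $8(3/4)^{k/4}\leq\delta$. Then choose $r\geq64C_0k$ so that
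\[
2^{k+2}(64C_0k/r)^{k/32}\leq\delta\qquad\text{and}\qquad2(8C_0/r)^{1/4}\leq\varepsilon/2.
\]
By Step 3, each $W\in\cW_q$ is a witness with probability at most $3\cdot2^q\delta^{q/2}$. A witness therefore exists with probability at most $\varepsilon/2$. If there is none then \eqref{eq:alt1} holds, and Step 2 completes the proof.
\end{proof}

We next express the spin system as a random network.

\medskip
\noindent\textbf{The loop representation.}
Let $n=2S$. We realise the spin at $x$ on the symmetric subspace of $n$ copies of $\mathbb C^2$, which we call the \textbf{lines} at $x$. In terms of the Pauli matrices $X,Y,Z$ of these lines,
\[
(S^1_x,S^2_x,S^3_x)=\frac12\sum_{i=1}^n(Z_{x,i},X_{x,i},Y_{x,i}).
\]
On a pair of lines, define $\mathsf C=\sum_{a,b}|ab\rangle\langle ba|$ and $\mathsf B=\sum_{a,b}|aa\rangle\langle bb|$ in the eigenbasis of $Z$. With $u_e=(1+\Delta_e)/2\in[0,1]$, we have
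\[
u_e\mathsf C+(1-u_e)\mathsf B=\tfrac12\bigl(1+Z\otimes Z+X\otimes X+\Delta_e\,Y\otimes Y\bigr).
\]
Up to an additive constant, $-H_{\Lambda,h}$ is therefore $\frac h2\sum_{x,i}Z_{x,i}$ plus the sum of $\frac12J_e(u_e\mathsf C+(1-u_e)\mathsf B)$ over all edges $e=\{x,y\}\subseteq\Lambda$ and all pairs of a line at $x$ and a line at $y$. For each such pair, place \textbf{crosses} and \textbf{bars} on $[0,\beta]$ as independent Poisson processes of rates $u_eJ_e/2$ and $(1-u_e)J_e/2$. Both are called \textbf{links}. A path travelling in time along a line changes line at each link that it meets. It keeps its direction at a cross and reverses it at a bar.

Let $\lambda\geq2$ be a constant to be chosen, and suppose that $\beta\geq\lambda/n^2$. Put $K=\lfloor\beta n^2/\lambda\rfloor$ and $a=\beta/K$, so that
\begin{equation}\label{eq:a}
\lambda\leq an^2\leq2\lambda\qquad\text{and}\qquad K+1\leq\beta n^2.
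\end{equation}
We call $[ja,(j+1)a]$ the $j$th \textbf{slab}. For $x\in\Lambda$ and $0\leq j\leq K$, we interrupt the lines at $x$ at time $ja$ by a node $(x,j)$, and we join the upper ports of $(x,K)$ directly to the lower ports of $(x,0)$. The links then determine a wiring. At every node choose an independent uniform bijection between the two sides. Space-time now decomposes into loops $\gamma$, and we write $|\gamma|$ for the total time that $\gamma$ spends on the lines. Let $\E_0$ denote expectation over the links and bijections.

The projection $\Pi$ onto the product of the symmetric subspaces commutes with $H=H_{\Lambda,h}$. Hence the partition function is $\mathcal Z(h)=\Tr[\Pi(e^{-aH}\Pi)^K]$, with the trace taken over all the lines. Write each $\Pi$ as an average of permutations and expand each $e^{-aH}$ over its links, as in \cite{AN,U}. The operators $\mathsf C$, $\mathsf B$ and the permutations force the eigenvalue of $Z$ to be constant along each loop. Summing over its two values gives
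\begin{equation}\label{eq:loops}
\mathcal Z(h)=c\,\E_0\prod_\gamma2\cosh(h|\gamma|/2),
\end{equation}
where $c>0$ does not depend on $h$.

Given a set $A$ of pinned nodes, let $\ell$ be the number of loops that avoid $A$, and let $\pr$ be the probability measure with density $2^\ell/\E_0[2^\ell]$. Loops that visit no node are determined by the links. Thus, under $\pr$, the wiring and the bijections at the free nodes form a random network.

\medskip
\noindent\textbf{The skeleton.}
For $j\in\Z$, let $\Gamma_j$ be the graph on $V\times\{j,j+1\}$ with the following edges:
\begin{itemize}
\item $\{(x,j),(x,j+1)\}$ for each $x\in V$;
\item $\{(x,j),(y,j+1)\}$ and $\{(y,j),(x,j+1)\}$ for each $e=\{x,y\}$ with $\Delta_e\geq0$;
\item $\{(x,j),(y,j)\}$ for each $e=\{x,y\}$ with $\Delta_e<0$.
\end{itemize}
The \textbf{preferred} links on $e$ are the crosses if $\Delta_e\geq0$ and the bars otherwise. The union of the graphs $\Gamma_j$ has degrees at most $R'=2R+2$. If $x$ and $y$ are adjacent in $G$, then $(x,j)$ and $(y,j)$ are at distance at most $2$ in $\Gamma_j$.

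\begin{lemma}\label{lem:thick}
Given $R$, $M$ and $\delta$, there exist $\lambda\geq2$ and $n_0$ such that the following holds for $n\geq n_0$ and any set $A$ of pinned nodes. If $F$ is a set of active edges of $\Gamma_0\cup\cdots\cup\Gamma_{K-1}$ whose endpoints are all nodes, then $F$ satisfies \eqref{eq:thin}. Moreover, a given line meets a link in a given slab with probability at most $2R^2\lambda/n$.
\end{lemma}

\begin{proof}
We use the following comparison of Georgii and K\"uneth \cite{GK}. Suppose that a point process has a positive density with respect to a Poisson process of finite intensity $\nu$, and that adding a point always multiplies this density by a factor in $[\frac12,2]$. Then it stochastically dominates the Poisson process of intensity $\nu/2$ and is dominated by that of intensity $2\nu$. Adding a link changes $\ell$ by at most one, so this applies to the links under $\pr$, conditionally on the bijections.

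At doubled intensity, the number of links on a given line in a given slab is Poisson with mean at most $R^2na\leq2R^2\lambda/n$. This proves the last assertion.

Consider an edge of $F$ that belongs to $\Gamma_j$ and lies over the sites $x$ and $y$, where possibly $x=y$. A line with no link in slab $j$ gives a wire from $(x,j)$ to $(x,j+1)$. A preferred link that is the only link of the slab on each of its two lines gives a wire along each corresponding edge of $\Gamma_j$. In both cases the sides that are joined depend only on the edge. So if the edge is thin, one of the following happens in slab $j$:
\begin{enumerate}
\item[(a)] $x\neq y$, and there are fewer than $M$ preferred links between $x$ and $y$;
\item[(b)] some line at $x$ or $y$ meets two links, or more than $n-M$ links meet lines at $x$ or $y$.
\end{enumerate}
Let $\eta\in(0,1)$. Event (a) is decreasing. At halved intensity the number of preferred links is Poisson with mean at least $an^2/8\geq\lambda/8$, so (a) has probability at most $\eta$ if $\lambda$ is large. Event (b) is increasing. At doubled intensity it has probability at most
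\[
n\Bigl(\frac{2R^2\lambda}n\Bigr)^2+\frac{4R^2\lambda}{n-M},
\]
which is at most $\eta$ once $n$ is large.

Under either Poisson law, these events depend only on the links of slab $j$ that meet $x$ or $y$. Hence any set of edges contains a fraction at least $1/C$ whose events are independent, where $C=C(R)$. If every edge of a non-empty set $F$ is thin, then (a) holds for at least half of them or (b) does. Summing over this half bounds the probability by $2^{|F|+1}\eta^{|F|/2C}$, which is at most $\delta^{|F|}$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M$ and $\delta$ from Theorem~\ref{thm:network}, with parameters $R'$ and $\varepsilon/2$, and then take $\lambda$ and $n_0$ from Lemma~\ref{lem:thick}. Let $S_0=\max\{\lambda,n_0,2R^2\lambda/\varepsilon\}$. Then $n\geq n_0$, $\beta\geq\lambda/n^2$ and $2R^2\lambda/n\leq\varepsilon/2$.

In case (1), pin the nodes $(x,j)$ with $x\in\partial\Lambda$. In case (2), also pin all nodes with $j\in\{0,K\}$. Let $(x,j)$ be a free node with $j<K$, and let $\phi$ be an $R$-regular map into $G$, from $\Z^3$ or $\Z^2$ respectively, with $\phi(0)=x$. In case (1) we use the skeleton $\Gamma_j$ and the map $z\mapsto(\phi(z),j)$. In case (2) we use the skeleton $\bigcup_{i\in\Z}\Gamma_i$ and the map $(z,i)\mapsto(\phi(z),j+i)$. Both maps are $R'$-regular on $\Z^3$. By the choice of pinned nodes, every neighbour of a free node is a node, and every active edge belongs to $\Gamma_0\cup\cdots\cup\Gamma_{K-1}$. Lemma~\ref{lem:thick} and Theorem~\ref{thm:network} show that each port of $(x,j)$ lies on a closed loop with probability at most $\varepsilon/2$.

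Let $\mathcal L$ be the total length of the loops that visit $A$. The part of a line inside a slab contributes its full length $a$ to $\mathcal L$, unless it meets a link or the port at its lower end lies on a closed loop. Therefore
\[
\E[\mathcal L]\geq(1-\varepsilon)\beta n|\Lambda|.
\]
At most $n|A|$ loops visit $A$, so \eqref{eq:loops} gives
\[
\mathcal Z(h)\geq c\,\E_0\bigl[2^\ell e^{h\mathcal L/2}\bigr]\qquad\text{and}\qquad\mathcal Z(0)\leq c\,2^{n|A|}\,\E_0\bigl[2^\ell\bigr].
\]
The function $\log\mathcal Z$ is convex, with derivative $\beta|\Lambda|m_\Lambda(\beta,h)$. Combining this with Jensen's inequality, we obtain
\[
\beta h|\Lambda|\,m_\Lambda(\beta,h)\geq\log\frac{\mathcal Z(h)}{\mathcal Z(0)}\geq\frac h2\,\E[\mathcal L]-n|A|\geq(1-\varepsilon)\beta hS|\Lambda|-n|A|.
\]
By \eqref{eq:a}, we have $|A|\leq\beta n^2|\partial\Lambda|$ in case (1) and $|A|\leq\beta n^2|\partial\Lambda|+2|\Lambda|$ in case (2). Dividing by $\beta h|\Lambda|$ and substituting $n=2S$ gives the two claimed inequalities.
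\end{proof}

\end{document}
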